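\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,booktabs,xcolor}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=green!50!black]{hyperref}
\newtcolorbox{keybox}{colback=gray!20,colframe=gray!20,boxrule=0pt,arc=0mm,breakable}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\title{Exact Khinchin Constants and a Phase Transition\\on Finite Product Spaces}
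\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $L_2$ norm of a degree-$k$ function of independent finite-valued variables exceeds its $L_1$ norm by at most an exponential factor in $k$. We determine the optimal base of this exponential for every finite probability space. If the smallest atom has mass $\lambda$, its square is
\[
 \max\Bigl\{\frac1\lambda,\ 1+\frac1{\sqrt{\lambda(1-\lambda)}}\Bigr\}.
\]
The two branches meet at $\lambda_*=0.3176\ldots$. For $\lambda\le\lambda_*$ we obtain the exact best constant in every degree, and indicators of subcubes attain it. In particular, $\|f\|_2\le m^{k/2}\|f\|_1$ holds for all degree-$k$ functions on $[m]^n$, for all $n$ and $k$, if and only if $m\ge4$.

The upper bound covers every $L_q$ norm, values in any normed space, unequal factors, and arbitrary families of interacting coordinates. It yields an entropic Schwartz--Zippel lemma with no loss on alphabets of size at least three. It also gives $\|f\|_2\le\sqrt{6D}\,\|f\|_1$ for sums of periodic sequences with periods at most $D$. The proof reduces the problem to holomorphic functions on the disc that agree at the origin, and solves that problem using the Schwarz--Pick lemma and sharp hypercontractivity on a single factor.
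\end{abstract}

\noindent{\small\textbf{Keywords:} Khinchin inequality, moment comparison, product spaces, low-degree functions, hypercontractivity, Schwartz--Zippel lemma.}

\tableofcontents

\section{Introduction}

A function of many independent variables that involves only low-order interactions cannot be supported on a very small set. If $f\neq0$ is a sum of functions of at most $k$ coordinates of $[m]^n$, then it is nonzero on at least a fraction $m^{-k}$ of the inputs. This form of the Schwartz--Zippel lemma is exact, but it does not distinguish small values from large ones. Its quantitative counterpart is a Khinchin-type inequality
\[
 \|f\|_2\le C^k\|f\|_1,
\]
with $C$ independent of $n$. Such inequalities underlie anticoncentration bounds for low-degree functions \cite{AH11,OD14}.

For linear forms in random signs the best constant is $\sqrt2$ \cite{Sza76,LO94}. In higher degree, the usual proof combines hypercontractivity with H\"older's inequality, and it is lossy. On the Boolean cube, Lifshitz asked in 2014 for the optimal base, and whether it equals $\sqrt2$; the published bounds are $\sqrt3$ and $2.408\ldots$ \cite{IX26}. For a general factor with smallest atom $\lambda$, the standard bound \cite[Section~10.2]{OD14} has base
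\begin{equation}\label{eq:old}
 c(\lambda)=\Bigl(\frac{1-\lambda}{\lambda}\Bigr)^{1/(2-4\lambda)},\qquad c(1/2)=e.
\end{equation}

\begin{keybox}
\textbf{Quantitative question.} What is the optimal base $C$, and how does it depend on the distribution of a single coordinate?
\end{keybox}

The bound on the support suggests a candidate. On $[m]^n$, the indicator of a subcube of codimension $k$ has $\|f\|_2/\|f\|_1=m^{k/2}$. If this were the largest ratio, the Schwartz--Zippel lemma would pass from supports to norms at no cost.

\begin{keybox}
\textbf{Extremal question.} On which product spaces do indicators of subcubes maximize the ratio $\|f\|_2/\|f\|_1$ in every degree?
\end{keybox}

We answer both questions for all finite probability spaces.

\medskip\noindent\textbf{An illustrative example.}
Subcube indicators have a competitor. If $h$ has degree $k/2$, then $f=h^2$ has degree at most $k$ and
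\[
 \frac{\|f\|_2}{\|f\|_1}=\Bigl(\frac{\|h\|_4}{\|h\|_2}\Bigr)^2 .
\]
Thus every near-extremizer of $(2,4)$-hypercontractivity gives an example. The table compares the two resulting bases on $[m]^n$ with the upper bound \eqref{eq:old}.
\begin{center}
\begin{tabular}{lcccc}
\toprule
 &$m=2$&$m=3$&$m=4$&$m=5$\\
\midrule
subcube indicators&$1.414$&$1.732$&$\mathbf{2}$&$\mathbf{2.236}$\\
squares&$\mathbf{1.732}$&$\mathbf{1.767}$&$1.819$&$1.871$\\
upper bound \eqref{eq:old}&$2.718$&$2.828$&$3$&$3.175$\\
\bottomrule
\end{tabular}
\end{center}
Squares win on small alphabets and indicators win on large ones. Our main theorem shows that no third construction, and no combination of these two, does better.

\subsection{Preliminaries}

Let $(\Omega_i,\pi_i)$, $i\in[n]$, be finite probability spaces. Each has at least two points, all of positive mass, and $\lambda_i\in(0,1/2]$ denotes its smallest atom. Norms $\|f\|_p=(\E\|f\|_X^p)^{1/p}$ refer to the product measure, where $X$ is a normed space. A real normed space embeds isometrically in a complex one, and our functions have finitely many values. We may therefore take $X$ complex and finite-dimensional. Logarithms are natural.

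\begin{definition}[Interaction family]
For a nonempty family $\cK$ of subsets of $[n]$, let $V_\cK(X)$ consist of the sums $f=\sum_{S\in\cK}f_S$ in which $f_S:\prod_i\Omega_i\to X$ depends only on the coordinates in $S$. If $\cK$ consists of all sets of size at most $k$, we say that $f$ has degree at most $k$.
\end{definition}

\begin{definition}[Best constant]
For a finite probability space $(\Omega,\pi)$, let $C_{p,q}(\pi,k)$ be the supremum of $\|f\|_q/\|f\|_p$ over all $n$ and all nonzero real $f$ of degree at most $k$ on $(\Omega^n,\pi^{\otimes n})$.
\end{definition}

\noindent\textbf{The hypercontractive constant.}
For $q>1$ and $0<\lambda<1/2$, put $L=\log((1-\lambda)/\lambda)$ and
\[
 \gamma_q(\lambda)=\left(\frac{\sinh\bigl(L-\frac{L}{2q}\bigr)}{\sinh\frac{L}{2q}}\right)^{1/2},
 \qquad \gamma_q(1/2)=\sqrt{2q-1}.
\]
On a single factor, write $T_rh=\E h+r(h-\E h)$. We use the following result of Bonami \cite{Bon70} for $\lambda=1/2$, of Lata\l a and Oleszkiewicz \cite{LO00,Ole03} for two-point spaces, and of Wolff \cite{Wol07} in general. See also \cite[Theorem~10.18]{OD14}.

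\begin{theorem}[Sharp hypercontractivity on one factor]\label{thm:hyper}
Let $(\Omega,\pi)$ have smallest atom $\lambda$, and let $q>1$ and $r\in[0,1]$. Then $\|T_rh\|_{2q}\le\|h\|_2$ for all real $h$ on $\Omega$ if and only if $r\le1/\gamma_q(\lambda)$.
\end{theorem}

The base in our results is
\[
 \beta_q(\lambda)=\max\bigl\{\lambda^{-1+1/q},\ \gamma_q(\lambda)\bigr\}.
\]

\noindent\textbf{Further notation.}
Let $\T$ be the unit circle with normalized arc length $dz$, and let $P_r(z)=(1-r^2)/|z-r|^2$ be the Poisson kernel. \emph{Holomorphic} always means holomorphic in a neighbourhood of the closed unit disc. We write $q'=q/(q-1)$.

\subsection{Contributions}

\subsubsection{Sharp moment comparison}

The following theorem answers the quantitative question.

\begin{keybox}
\begin{theorem}[Moment comparison on product spaces]\label{thm:main}
Let $1<q<\infty$. For every family $\cK$, every normed space $X$, and every $f\in V_\cK(X)$,
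\begin{equation}\label{eq:main}
 \|f\|_q\le\Bigl(\max_{S\in\cK}\prod_{i\in S}\beta_q(\lambda_i)\Bigr)\|f\|_1 .
\end{equation}
This bound is sharp in two senses.
\begin{enumerate}
\item[(i)] If $\lambda_i^{-1+1/q}\ge\gamma_q(\lambda_i)$ for all $i$, then the indicator of a subcube attains equality, for every $\cK$.
\item[(ii)] For every $(\Omega,\pi)$ with smallest atom $\lambda$, we have $\lim_{k\to\infty}C_{1,q}(\pi,k)^{1/k}=\beta_q(\lambda)$.
\end{enumerate}
\end{theorem}
\end{keybox}

For each fixed $q$, the condition in (i) holds for all sufficiently small atoms, since $\gamma_q(\lambda)\sim\lambda^{-(1-1/q)/2}$ as $\lambda\to0$. For $q=2$ the threshold is explicit, which answers the extremal question.

\begin{corollary}[Phase transition]\label{cor:phase}
Let $\lambda_*=0.3176\ldots$ be the real root of $\lambda=(1-\lambda)^3$, and let $(\Omega,\pi)$ have smallest atom $\lambda$.
\begin{itemize}
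\item If $\lambda\le\lambda_*$, then $C_{1,2}(\pi,k)=\lambda^{-k/2}$ for every $k$.
\item If $\lambda>\lambda_*$, then $C_{1,2}(\pi,k)^{2/k}\to1+1/\sqrt{\lambda(1-\lambda)}$, which exceeds $1/\lambda$.
\end{itemize}
In particular, $\|f\|_2\le m^{k/2}\|f\|_1$ holds for all $n$, $k$ and all $f$ of degree at most $k$ on the uniform space $[m]^n$ exactly when $m\ge4$. The optimal base is $(1+3/\sqrt2)^{1/2}$ for $m=3$ and $\sqrt3$ for $m=2$.
\end{corollary}

\subsubsection{One coordinate determines the base}

Theorem~\ref{thm:main} follows from a reduction that works for every $p\ge1$.

\begin{definition}[Admissible radius]
Let $1\le p<q<\infty$. A \emph{glued family} on $\Omega$ is a tuple $u=(u_a)_{a\in\Omega}$ of scalar holomorphic functions such that $u_a(0)$ does not depend on $a$. We view $u(z)$ as a function on $\Omega$. A number $r\in(0,1)$ is \emph{$(p,q)$-admissible} for $\pi$ if every glued family satisfies
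\[
 \|u(r)\|_q\le\max_{z\in\T}\|u(z)\|_p .
\]
Let $r_{p,q}(\pi)$ be the largest such $r$; it exists by Lemma~\ref{lem:adm}.
\end{definition}

\begin{keybox}
\begin{theorem}[Reduction to one coordinate]\label{thm:reduction}
Let $1\le p<q<\infty$. Every $f\in V_\cK(X)$ satisfies
\begin{equation}\label{eq:reduction}
 \|f\|_q\le\Bigl(\max_{S\in\cK}\prod_{i\in S}\frac1{r_{p,q}(\pi_i)}\Bigr)\|f\|_p .
\end{equation}
Moreover, $\lim_{k\to\infty}C_{p,q}(\pi,k)^{1/k}=1/r_{p,q}(\pi)$ for every $\pi$.
\end{theorem}
\end{keybox}

\subsubsection{Entropy, anticoncentration and periodic sequences}

Letting $q$ decrease to $1$ replaces the size of the support in the Schwartz--Zippel lemma by a Shannon entropy.

\begin{corollary}[Entropic Schwartz--Zippel lemma]\label{cor:entropy}
Let $f\ne0$ have degree at most $k$ on $[m]^n$, and let $\nu$ be the probability distribution proportional to $|f|$. Its Shannon entropy satisfies
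\[
 H(\nu)\ge(n-k)\log m\quad(m\ge3),\qquad H(\nu)\ge n\log2-k\quad(m=2).
\]
For $m\ge3$ and $k\le n$, subcube indicators attain equality. For $m=2$, the term $k$ cannot be replaced by $ck$ with a constant $c<1$.
\end{corollary}

\begin{corollary}[Exceeding the mean]\label{cor:mean}
If $\pi$ has smallest atom $\lambda\le\lambda_*$, every nonconstant real $f$ of degree at most $k$ on $(\Omega^n,\pi^{\otimes n})$ satisfies $\Pp(f>\E f)\ge\lambda^k/4$. This is optimal up to the factor $4$.
\end{corollary}

Unequal factors arise naturally from the Chinese remainder theorem.

\begin{corollary}[Sums of periodic sequences]\label{cor:periodic}
Let $D\ge1$ be an integer, and let $f:\mathbb Z\to\C$ be a sum of periodic sequences, each of period at most $D$. With norms taken over a common period,
\[
 \|f\|_2\le\sqrt{6D}\,\|f\|_1 .
\]
The indicator of the multiples of $D$ has ratio $\sqrt D$.
\end{corollary}

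\subsection{Related work}

\noindent\textbf{Khinchin inequalities in higher degree.}
Szarek \cite{Sza76} found the best $L_1$--$L_2$ constant for Rademacher sums, and Lata\l a and Oleszkiewicz \cite{LO94} extended it to normed spaces. Oleszkiewicz \cite{Ole03} treated sums of biased signs. For degree $k$ on the Boolean cube, Eskenazis and Ivanisvili \cite{EI20} lowered the base $e$ using complex hypercontractivity and conformal mapping. Ivanisvili and Xie \cite{IX26} record that this argument gives $2.408\ldots$, and they prove the lower bound $\sqrt3$. The lower bound in the case $m=2$ of Corollary~\ref{cor:phase} is therefore theirs. For general factors, the best earlier bound we know is \eqref{eq:old}. It exceeds $\beta_2(\lambda)$ for every $\lambda$, although it has the correct order as $\lambda\to0$. For homogeneous chaos, the base $\sqrt e$ is known in the Gaussian and Rademacher cases \cite{LC02,IT19}.

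\smallskip\noindent\textbf{Complex-analytic tools.}
Using the degree as the order of a zero or pole in an auxiliary complex variable is central to \cite{EI20}. Our induction over holomorphic families is in the spirit of complex interpolation \cite{CCRSW82}. Taking square roots of zero-free functions to reach a Hilbert-space exponent is a classical device for Hardy spaces, used for contractive inequalities by Weissler \cite{Wei80}. Bayart \cite{Bay02} and Helson \cite{Hel06} iterate such inequalities on the polydisc. There each coordinate has its own complex variable. Here all coordinates share one, so Minkowski's inequality does not supply the induction step. The averaging in Lemma~\ref{lem:average} is a special case of Aleksandrov's disintegration along an inner function.

\smallskip\noindent\textbf{Anticoncentration and uncertainty.}
Lower bounds on $\Pp(f>\E f)$ that are exponential in the degree appear in \cite{AH11} and \cite[Section~10.2]{OD14}. Corollary~\ref{cor:mean} uses their Cauchy--Schwarz argument with the exact moment constant. The optimality statement for $m=2$ in Corollary~\ref{cor:entropy} uses the concentrated polynomials of Polyanskiy and Samorodnitsky \cite{PS19}, in the quantitative form given by Weinberger \cite{Wei26}.

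\section{Technical overview}

\subsection{From degree to a gluing condition}

Suppose first that the factors are identical. If $f$ has degree at most $k$, then $F(z)=z^kf$ is a holomorphic family in which a term involving $j$ coordinates vanishes to order at least $j$ at $z=0$. We prove $\|F(r)\|_q\le\max_\T\|F\|_p$ for all families with this property. For $F=z^kf$, this reads $r^k\|f\|_q\le\|f\|_p$.

Fixing the last coordinate to a value $a$ gives a family $F_a$ of the same type in one fewer variable. These restrictions are linked, because $(F_a-F_b)/z$ is again such a family. Hence the induction hypothesis applies to every combination of $F_a$ and $F_b$ whose coefficients have simple poles at the origin with opposite residues. One explicit combination bounds $\|F_a(r)\|_q$ by $|u_a(r)|$, for a scalar glued family $u$ with essentially the same boundary norms. Admissibility of $r$ then closes the induction.

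For unequal factors, we glue coordinate $i$ to order $m_i$ and let $r\to1$, keeping $r^{m_i}$ close to the $i$th critical radius.

\subsection{The two branches}

Let $p=1$. If the functions $u_a$ have no zeros, their square roots are again glued, and the one-coordinate problem becomes $(2,2q)$-hypercontractivity. This produces the branch $\gamma_q$. Zeros introduce M\"obius factors. After dualizing the $L_q$ norm, we show that these factors cannot help as long as the dual weight is at most $1/r$. The largest possible dual weight is $\lambda^{-1+1/q}$, which produces the other branch.

\subsection{Limitations and open questions}

\noindent\textbf{Above the transition.} For $\lambda>\lambda_*$ we determine the base, but not the exact constant in each degree.

\smallskip\noindent\textbf{Other exponents.} For $p>1$, Theorem~\ref{thm:reduction} characterizes the base, but we do not evaluate $r_{p,q}$. The induction uses the triangle inequality and does not cover $p<1$.

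\smallskip\noindent\textbf{Homogeneous chaos.} Our results do not improve the base $\sqrt e$ for homogeneous Rademacher chaos. In particular, they do not decide whether the constant $2^{k/2}$, conjectured by Pe\l czy\'nski for $k=2$ (see \cite{IX26}), holds in all degrees.

\section{From one coordinate to many}

Throughout this section, $1\le p<q<\infty$.

\subsection{Three elementary facts}

\begin{lemma}[Zero-free majorants]\label{lem:major}
Let $A\ge0$ be continuous on $\T$ and let $\eps>0$. There is a polynomial $Q$ with $Q(0)$ real such that $O=e^Q$ satisfies $A\le|O|^p\le A+\eps$ on $\T$.
\end{lemma}
\begin{proof}
Approximate $p^{-1}\log(A+\eps/2)$ uniformly by a real trigonometric polynomial. Such a polynomial equals $\operatorname{Re}Q$ on $\T$ for some $Q$ with $Q(0)$ real.
\end{proof}

\begin{lemma}[Averaging over roots]\label{lem:average}
Let $0<r<1$, let $m\ge1$ be an integer, and put $t=r^m$. For continuous $\alpha\ge0$ on $\T$, define the continuous function
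\[
 \cM\alpha(w)=\frac1{mP_t(w)}\sum_{z^m=w}\alpha(z)P_r(z).
\]
Then every continuous $h$ on $\T$ satisfies
\[
 \int_\T h(z^m)\alpha(z)P_r(z)\,dz=\int_\T h(w)\,\cM\alpha(w)\,P_t(w)\,dw .
\]
\end{lemma}
\begin{proof}
Apply $\int_\T\Phi(z)\,dz=\int_\T m^{-1}\sum_{z^m=w}\Phi(z)\,dw$ to the integrand on the left.
\end{proof}

\begin{lemma}[Admissible radii]\label{lem:adm}
The $(p,q)$-admissible radii for $\pi$ form an interval $(0,r_{p,q}(\pi)]$, with $r_{p,q}(\pi)\le\lambda^{1/p-1/q}<1$. If $t$ is admissible, every glued family satisfies
\begin{equation}\label{eq:integral-adm}
 \|u(t)\|_q^p\le\int_\T\|u(w)\|_p^p\,P_t(w)\,dw .
\end{equation}
\end{lemma}
\begin{proof}
If $r$ is admissible and $r'<r$, apply the definition to $z\mapsto u(r'z/r)$ and use the maximum principle. This shows that $r'$ is admissible. By continuity, a limit in $(0,1)$ of admissible radii is admissible. If $a_0$ has mass $\lambda$, the family $u_a(z)=z\one_{\{a=a_0\}}$ gives $r\lambda^{1/q}\le\lambda^{1/p}$. Admissible radii exist because $(1,q)$-admissibility implies $(p,q)$-admissibility, and Proposition~\ref{prop:site} below, whose proof does not use this lemma, provides $(1,q)$-admissible radii.

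For \eqref{eq:integral-adm}, take $O$ from Lemma~\ref{lem:major} with $A=\|u\|_p^p$. The family $u/O$ is glued and has $L_p$ norm at most one on $\T$. Hence
\[
 \|u(t)\|_q^p\le|O(t)|^p\le\int_\T|O|^pP_t\le\int_\T\|u\|_p^pP_t+\eps,
\]
where the middle step uses subharmonicity of $|O|^p$. Let $\eps\to0$.
\end{proof}

\subsection{The induction}

Fix positive integers $m_1,\dots,m_n$ and write $m(S)=\sum_{i\in S}m_i$. For $0\le j\le n$, let $\cA_j$ consist of the functions
\[
 F(z,x)=\sum_{S\subseteq[j]}z^{m(S)}G_S(z,x),\qquad x\in\Omega_1\times\dots\times\Omega_j,
\]
where $G_S$ is $X$-valued, holomorphic in $z$, and depends only on the coordinates of $x$ in $S$. We write $F(z)$ for $F(z,\cdot)$. The class $\cA_j$ is closed under sums and under multiplication by scalar holomorphic functions of $z$.

\begin{proposition}[Tensorization]\label{prop:tensor}
Let $0<r<1$, and suppose that $r^{m_i}$ is $(p,q)$-admissible for $\pi_i$ for every $i$. Then every $F\in\cA_j$, $0\le j\le n$, satisfies
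\begin{equation}\label{eq:tensor}
 \|F(r)\|_q^p\le\int_\T\|F(z)\|_p^p\,P_r(z)\,dz .
\end{equation}
\end{proposition}
\begin{proof}
For $j=0$, use the Poisson formula and convexity of $\|\cdot\|_X^p$. Let $j\ge1$ and assume the claim for $j-1$. Put $m=m_j$ and $t=r^m$, and define $\cM$ as in Lemma~\ref{lem:average}.

\emph{Step 1: restricting the last coordinate.}
For $a\in\Omega_j$, let $F_a$ be the restriction of $F$ to $x_j=a$. Terms with $j\notin S$ do not depend on $a$, while terms with $j\in S$ carry the factor $z^mz^{m(S\setminus\{j\})}$. Therefore
\begin{equation}\label{eq:glue}
 F_a\in\cA_{j-1},\qquad F_a-F_b\in z^m\cA_{j-1}\qquad(a,b\in\Omega_j).
\end{equation}
Put $\alpha_a(z)=\|F_a(z)\|_p^p$. Fix $\eps>0$ and use Lemma~\ref{lem:major} to choose zero-free functions $O_a$ with
\[
 O_a(0)>0,\qquad \cM\alpha_a\le|O_a|^p\le\cM\alpha_a+\eps\quad\text{on }\T .
\]
Choose $b$ minimizing $O_b(0)$, and set $\ell_a=O_b(0)/O_a(0)\in(0,1]$.

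\emph{Step 2: a combination whose poles cancel.}
Fix $a$ and write $\ell=\ell_a$. Define
\[
 \varphi(w)=\frac{(1+\ell w)^2}{w},\qquad
 \psi(w)=\frac\ell t\cdot\frac{(w-t)(1-tw)}{w},
\]
and, with $w=z^m$,
\[
 G(z)=\frac{\varphi(w)}{O_a(w)}F_a(z)+\frac{\psi(w)}{O_b(w)}F_b(z).
\]
By \eqref{eq:glue}, $F_a=F_b+wH$ for some $H\in\cA_{j-1}$. Thus
\[
 G=\frac{w\varphi(w)}{O_a(w)}H+\Bigl(\frac{\varphi(w)}{O_a(w)}+\frac{\psi(w)}{O_b(w)}\Bigr)F_b .
\]
As a function of $w$, the coefficient of $F_b$ has at most a simple pole at $0$. Its residue is $1/O_a(0)-\ell/O_b(0)=0$. Both coefficients are therefore holomorphic, and $G\in\cA_{j-1}$.

\emph{Step 3: estimating the combination.}
For $w\in\T$ we have $|1-tw|=|w-t|$, so
\[
 |\varphi(w)|+|\psi(w)|=|1+\ell w|^2+\frac\ell t|w-t|^2
 =(1+\ell t)\Bigl(1+\frac\ell t\Bigr)=:M .
\]
The right side is constant because the two terms containing $\operatorname{Re}w$ cancel. For $z\in\T$, the triangle inequality and convexity of $x\mapsto x^p$ give
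\[
 \|G(z)\|_p^p\le M^{p-1}\left(|\varphi(w)|\frac{\alpha_a(z)}{|O_a(w)|^p}+|\psi(w)|\frac{\alpha_b(z)}{|O_b(w)|^p}\right).
\]
Integrate against $P_r$. By Lemma~\ref{lem:average} and the choice of the majorants,
\[
 \int_\T\|G\|_p^pP_r\le M^{p-1}\int_\T(|\varphi|+|\psi|)P_t=M^p .
\]
The induction hypothesis now yields $\|G(r)\|_q\le M$. At $z=r$ we have $w=t$, $\psi(t)=0$ and $\varphi(t)=(1+\ell t)^2/t$. Consequently,
\begin{equation}\label{eq:pick}
 \|F_a(r)\|_q\le|O_a(t)|\,\frac{t+\ell_a}{1+\ell_at}.
\end{equation}

\emph{Step 4: passing to a scalar family.}
Define
\[
 u_a(w)=O_a(w)\,\frac{w+\ell_a}{1+\ell_aw},
\]
where the fraction is identically one if $\ell_a=1$. These functions are holomorphic, $u_a(0)=O_b(0)$ for every $a$, and $|u_a|=|O_a|$ on $\T$. By \eqref{eq:pick}, $\|F(r)\|_q\le\|u(t)\|_q$. Since $t$ is admissible, \eqref{eq:integral-adm} and Lemma~\ref{lem:average} give
\[
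 \|F(r)\|_q^p\le\sum_a\pi_j(a)\int_\T(\cM\alpha_a+\eps)P_t
 =\int_\T\|F\|_p^pP_r+\eps .
\]
Letting $\eps\to0$ completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}

\begin{proof}
\emph{Step 1: upper bound.}
Write $r_i=r_{p,q}(\pi_i)$. For $0<r<1$, put $m_i=\lceil\log r_i/\log r\rceil$. Then $rr_i<r^{m_i}\le r_i$, so $r^{m_i}$ is admissible. Let $N=\max_{S\in\cK}m(S)$. For $f\in V_\cK(X)$, the family $F(z)=z^Nf$ belongs to $\cA_n$. Proposition~\ref{prop:tensor} gives
\[
 \|f\|_q\le r^{-N}\|f\|_p\le r^{-n}\Bigl(\max_{S\in\cK}\prod_{i\in S}r_i^{-1}\Bigr)\|f\|_p .
\]
Letting $r\to1$ proves \eqref{eq:reduction}.

\emph{Step 2: existence of the limit.}
Let $C_k$ be defined like $C_{p,q}(\pi,k)$, but with complex-valued functions. Splitting into real and imaginary parts shows that
\[
 C_{p,q}(\pi,k)\le C_k\le2\,C_{p,q}(\pi,k).
\]
Multiplying functions of disjoint sets of variables gives $C_{k+l}\ge C_kC_l$. By Fekete's lemma and Step~1, both sequences of $k$th roots converge to
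\[
 \beta:=\sup_{k\ge1}C_k^{1/k}\le1/r_{p,q}(\pi).
\]

\emph{Step 3: lower bound.}
Let $r_{p,q}(\pi)<t<1$. There is a glued family with $\max_\T\|u\|_p\le1$ and $\|u(t)\|_q=\kappa>1$. After truncating Taylor series and rescaling, we may assume that the $u_a$ are polynomials of degree at most $d$. Expand
\[
 \prod_{i=1}^nu_{x_i}(z)=\sum_{k=0}^{dn}z^kf_k(x),\qquad x\in\Omega^n .
\]
The constant term of $u_a$ does not depend on $a$. Each product contributing to $f_k$ therefore depends on at most $k$ coordinates, so $f_k$ has degree at most $k$. The left side has $L_p$ norm at most one on $\T$, and Cauchy's formula gives $\|f_k\|_p\le1$. Evaluating at $z=t$,
\[
 \kappa^n\le\sum_{k=0}^{dn}t^k\|f_k\|_q\le\sum_{k=0}^{dn}(t\beta)^k .
\]
If $t\beta\le1$, this fails for large $n$. Hence $\beta>1/t$. Let $t$ decrease to $r_{p,q}(\pi)$.
\end{proof}

\section{The one-coordinate problem in $L_1$}

In this section, $(\Omega,\pi)$ is a single factor with smallest atom $\lambda$, and $1<q<\infty$.

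\subsection{Two scalar inequalities}

The first lemma expresses hypercontractivity as a condition on dual weights.

\begin{lemma}[Dual form of hypercontractivity]\label{lem:dual}
Let $0<r\le1/\gamma_q(\lambda)$. If $\omega\ge0$ satisfies $\|\omega\|_{q'}\le1$ and $r^2\omega<1$, then
\[
 \E\,\frac{\omega-1}{1-r^2\omega}\le0 .
\]
\end{lemma}
\begin{proof}
Put $\xi=1/(1-r^2\omega)$ and $h=\E\xi+(\xi-\E\xi)/r$, so that $T_rh=\xi$. H\"older's inequality and Theorem~\ref{thm:hyper} give
\[
 r^2\E\omega\xi^2\le r^2\|\xi\|_{2q}^2\le r^2\E h^2=\E\xi^2-(1-r^2)(\E\xi)^2 .
\]
Thus $(1-r^2)(\E\xi)^2\le\E(1-r^2\omega)\xi^2=\E\xi$, and so $\E\xi\le1/(1-r^2)$. The claim follows from
\begin{equation}\label{eq:resolvent}
 \frac1{1-r^2y}-\frac1{1-r^2}=\frac{r^2}{1-r^2}\cdot\frac{y-1}{1-r^2y},
\end{equation}
applied with $y=\omega$.
\end{proof}

The second lemma shows when a M\"obius factor can be discarded.

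\begin{lemma}[Removing a M\"obius factor]\label{lem:mobius}
Let $0<r<1$, $0<\ell\le1$ and $0\le\omega\le1/r$. Put $y=\omega(r+\ell)/(1+r\ell)$. Then
\[
 \frac1\ell\cdot\frac{y-1}{1-r^2y}\le\frac{\omega-1}{1-r^2\omega}.
\]
\end{lemma}
\begin{proof}
Both denominators are positive, since $y\le\omega\le1/r$. Set
\[
 x=1-r\omega\ge0,\qquad N_1=(1+r)(\omega-1),\qquad D_1=(1+r)(1-r^2\omega).
\]
Expanding gives
\begin{align*}
 N&:=(1+r\ell)(y-1)=\ell N_1-(1-\ell)x,\\
 D&:=(1+r\ell)(1-r^2y)=D_1-r(1-\ell)x .
\end{align*}
The claim is $N/(\ell D)\le N_1/D_1$, and
\[
 \ell N_1D-ND_1=(1-\ell)\,x\,(D_1-r\ell N_1).
\]
The last factor is affine in $\ell$. It equals $D_1>0$ at $\ell=0$ and $(1+r)^2x\ge0$ at $\ell=1$. It is therefore nonnegative on $[0,1]$.
\end{proof}

\subsection{The critical radius}

\begin{proposition}[Admissibility in $L_1$]\label{prop:site}
A number $r\in(0,1)$ is $(1,q)$-admissible for $\pi$ if and only if $r\le1/\beta_q(\lambda)$.
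\end{proposition}
\begin{proof}
\emph{Step 1: necessity.}
Suppose that $r$ is admissible. The family $u_a(z)=z\one_{\{a=a_0\}}$, with $\pi(a_0)=\lambda$, gives $r\le\lambda^{1-1/q}$. For real $h$ on $\Omega$, the family
\[
 u(z)=\bigl(\E h+z(h-\E h)\bigr)^2
\]
is glued. It has $\|u(z)\|_1=\|h\|_2^2$ on $\T$ and $\|u(r)\|_q=\|T_rh\|_{2q}^2$. Theorem~\ref{thm:hyper} gives $r\le1/\gamma_q(\lambda)$.

For the converse, assume $r\le1/\beta_q(\lambda)$ and let $u$ be glued with $\max_\T\|u\|_1\le1$.

\emph{Step 2: separating the zeros.}
Fix $\eps>0$. By Lemma~\ref{lem:major} with $p=1$, there are zero-free entire functions $g_a$ with
\[
 e_a:=g_a(0)>0,\qquad |u_a|\le|g_a|^2\le|u_a|+\eps\quad\text{on }\T .
\]
Put $c=\min_ae_a^2$ and $\ell_a=c/e_a^2$. By the maximum principle, $|u_a/g_a^2|\le1$ on the disc. Applying this at the origin to an index attaining the minimum shows that the common value $u_a(0)$ has modulus at most $c$. Hence $|u_a(0)/g_a(0)^2|\le\ell_a$ for every $a$. The Schwarz--Pick lemma gives
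\begin{equation}\label{eq:sp}
 |u_a(r)|\le\frac{r+\ell_a}{1+r\ell_a}\,|\xi_a|^2,\qquad \xi:=g(r).
\end{equation}

\emph{Step 3: a Hilbert-space constraint.}
Let $\Pi$ be the orthogonal projection of $L_2(\pi)$ onto the span of $e=g(0)$. Since $(I-\Pi)g(0)=0$, the function
\[
 z\longmapsto\Pi g(z)+z^{-1}(I-\Pi)g(z)
\]
is holomorphic. On $\T$ its squared norm equals $\|g(z)\|_2^2\le1+\eps$. The maximum principle at $z=r$, after multiplication by $r^2$, yields
\begin{equation}\label{eq:ball}
 \E|\xi|^2-(1-r^2)\frac{|\E\,\xi e|^2}{\E e^2}\le r^2(1+\eps).
\end{equation}

\emph{Step 4: testing against a dual weight.}
Let $\omega\ge0$ satisfy $\|\omega\|_{q'}\le1$. Every atom has mass at least $\lambda$, so
\[
 \omega\le\lambda^{-1/q'}=\lambda^{-1+1/q}\le1/r .
\]
Put $y_a=\omega_a(r+\ell_a)/(1+r\ell_a)$. Since $e_a^2=c/\ell_a$, Lemmas~\ref{lem:mobius} and~\ref{lem:dual} give
\[
 \E\Bigl[e^2\,\frac{y-1}{1-r^2y}\Bigr]\le c\,\E\,\frac{\omega-1}{1-r^2\omega}\le0 .
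\]
By \eqref{eq:resolvent}, this means that $\E[e^2/(1-r^2y)]\le\E e^2/(1-r^2)$. The Cauchy--Schwarz inequality now gives
\[
 |\E\,\xi e|^2\le\E\bigl[(1-r^2y)|\xi|^2\bigr]\;\E\Bigl[\frac{e^2}{1-r^2y}\Bigr]
 \le\frac{\E e^2}{1-r^2}\Bigl(\E|\xi|^2-r^2\,\E\,y|\xi|^2\Bigr).
\]
Substituting into \eqref{eq:ball} shows that $\E\,y|\xi|^2\le1+\eps$. By \eqref{eq:sp}, $\E\,\omega|u(r)|\le1+\eps$. Taking the supremum over $\omega$ and letting $\eps\to0$ proves $\|u(r)\|_q\le1$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:phase}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:site} gives $r_{1,q}(\pi)=1/\beta_q(\lambda)$. Inequality \eqref{eq:main} and part (ii) follow from Theorem~\ref{thm:reduction}.

For (i), choose $S\in\cK$ attaining the maximum in \eqref{eq:main}, and choose $a_i\in\Omega_i$ of mass $\lambda_i$. The indicator of $\{x:x_i=a_i\text{ for all }i\in S\}$ lies in $V_\cK(\mathbb R)$. Its ratio of norms is $\prod_{i\in S}\lambda_i^{-1+1/q}$.
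\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phase}]
The identity $\sinh3v/\sinh v=1+2\cosh2v$, with $v=L/4$, gives
\[
 \gamma_2(\lambda)^2=1+2\cosh(L/2)=1+\frac1{\sqrt{\lambda(1-\lambda)}} .
\]
The final expression is also correct at $\lambda=1/2$. It is at most $1/\lambda$ exactly when $\lambda\le(1-\lambda)^3$, that is, when $\lambda\le\lambda_*$. Apply Theorem~\ref{thm:main} and note that $1/4<\lambda_*<1/3$.
\end{proof}

\section{Consequences}

\subsection{Proof of Corollary~\ref{cor:entropy}}

\begin{proof}
\emph{Step 1: the entropy bound.}
Theorem~\ref{thm:main} gives $\log(\|f\|_q/\|f\|_1)\le k\log\beta_q(1/m)$. Both sides tend to zero as $q\downarrow1$, and we compare their right derivatives there. The derivative on the left is $n\log m-H(\nu)$.

The logarithms of both branches of $\beta_q(\lambda)$ vanish at $q=1$. Their derivatives there are $\log(1/\lambda)$ and $(L/2)\coth(L/2)=L/(2-4\lambda)$, respectively. The second equals $1$ when $\lambda=1/2$. For $m\ge3$ it equals
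\[
 \frac{m}{2(m-2)}\log(m-1).
\]
This is at most $\log m$: for $m=3$ the inequality reads $2^3\le3^2$, and for $m\ge4$ the prefactor is at most one. Both entropy bounds follow. The indicator of a subcube of codimension $k$ has $H(\nu)=(n-k)\log m$.

\emph{Step 2: optimality for $m=2$.}
We use the following consequence of the subspace uncertainty principle in \cite{Wei26}, taken in dimension $n=j^2$. For each $\rho\in(0,1)$ and all large $j$, there are a nonzero real $h$ of degree at most $j$ on $\{-1,1\}^n$ and a set $E$ such that
\[
 \Pp(E)\le\exp\{-2j+C_\rho j^{1/3}\},\qquad \E[h^2\one_{E^c}]\le\rho\,\E h^2 .
\]
Take $f=h^2$ and $k=2j$. Then $\nu(E)\ge1-\rho$. The quantity $n\log2-H(\nu)$ is the relative entropy of $\nu$ with respect to the uniform measure. Data processing for the event $E$ gives
\[
 n\log2-H(\nu)\ge\nu(E)\log\frac1{\Pp(E)}-\log2\ge(1-\rho)k-O_\rho(k^{1/3}).
\]
Since $\rho$ is arbitrary, no coefficient below one is possible.
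\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:mean} and~\ref{cor:periodic}}

\begin{proof}[Proof of Corollary~\ref{cor:mean}]
Put $h=f-\E f$. By Cauchy--Schwarz and Corollary~\ref{cor:phase},
\[
 \tfrac12\|h\|_1=\E[h\one_{\{h>0\}}]\le\|h\|_2\,\Pp(h>0)^{1/2}
 \le\lambda^{-k/2}\|h\|_1\,\Pp(h>0)^{1/2}.
\]
The indicator of a subcube of measure $\lambda^k$ exceeds its mean with probability $\lambda^k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periodic}]
Choose a common multiple $N$ of $1,\dots,D$ in which the primes $2$ and $3$ occur with even exponents. Decompose a uniform residue modulo $N$ by the Chinese remainder theorem. Write its $2$-part in base $4$, its $3$-part in base $9$, and its $p$-part in base $p$ for each prime $p\ge5$. The digits are independent and uniform on alphabets of size at least four. For a digit with $m$ values, we therefore have $\beta_2(1/m)=\sqrt m$.

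Let $d=\prod_pp^{v_p}\le D$. A $d$-periodic sequence depends only on the lowest $\lceil v_2/2\rceil$ digits of the $2$-part, the lowest $\lceil v_3/2\rceil$ digits of the $3$-part, and the lowest $v_p$ digits of each remaining part. The product of the corresponding alphabet sizes is at most $6d$. Apply \eqref{eq:main} with $q=2$, taking $\cK$ to be the family of these digit sets for $d\le D$.
\end{proof}

\section*{AI methodology}
The proofs and the text were produced by an AI system. They have not been formally verified or checked by a human referee.

\end{document}
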